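\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\ct}{\mathrm{ct}}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\KS}{KS}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\length}{length}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

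\title[Families of supersingular curves]{Dimensions of families of smooth
supersingular curves in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Z$ be an irreducible subvariety of the moduli space of smooth curves
of genus $g$ over an algebraically closed field of characteristic $p>0$.
We prove that $\dim Z\leq g+o(g)$ if the geometric generic Jacobian of $Z$
is isogenous to an abelian variety defined over the ground field. The error
term is independent of $p$. In particular, the supersingular locus has
dimension at most $g+o(g)$ in every characteristic, whereas the $p$-rank
zero locus containing it has dimension $2g-3$. A filtration of the
Dieudonn\'e crystal shows that the generic curve of a larger family would
carry a line bundle with both $h^0$ and $h^1$ of the order of $g$. We exclude
this by degenerating a family of nearly maximal dimension to a chain of
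curves in which almost all of the genus lies on components of bounded genus.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\label{sec:introduction}

On how many parameters can a smooth supersingular curve of genus $g$
depend? For principally polarized abelian varieties, Li and Oort proved that
the supersingular locus has dimension $\lfloor g^2/4\rfloor$ \cite{LiOort}.
The dimension of its intersection with the open Torelli locus is not known.
This is the extreme case of the problem of finding the dimensions of the
Newton polygon strata of the moduli space of curves; see the survey of Pries
\cite{PriesSurvey}. For $g\geq9$ the expected dimension is negative.
Nevertheless, van der Geer and van der Vlugt constructed supersingular
families whose dimensions grow like $\log g$ in a fixed characteristic
\cite{GeerVlugt}.

A supersingular curve has $p$-rank zero, and Faber and van der Geer proved
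that the $p$-rank zero locus is pure of dimension $2g-3$
\cite[Thm.~2.3]{FaberGeer}. For $g\geq3$, the degenerations of Achter and
Pries show that none of its components is supersingular
\cite[Thm.~4.2 and \S5]{AchterPries}. The resulting bound $2g-4$ is the best
that we have found in the literature for fixed $p$ and large $g$. Harashita
has more precise results in genus four \cite{Harashita}. Urbanik and Yang
show that, for large $g$, the supersingular part of the Torelli locus is at
most zero-dimensional away from a closed locus independent of $p$
\cite{UrbanikYang}. That statement does not bound the families inside the
excluded locus.

Let $k$ be an algebraically closed field of characteristic $p>0$, and denote
by $\cM_{g/k}$ the moduli stack of smooth curves of genus $g$. We call an
abelian variety over an algebraically closed extension of $k$
\emph{isoconstant} if it is isogenous to the base change of an abelian
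variety over $k$. Supersingular abelian varieties are isoconstant. Our main
result halves the leading coefficient of the bound above.

\medskip
\noindent\textbf{Theorem~\ref{thm:dimension} (Dimension bound).}
\emph{For every $\varepsilon>0$ there is an integer $g_0$, independent of $p$
and $k$, with the following property. If $g\geq g_0$ and
$Z\subseteq\cM_{g/k}$ is an irreducible closed substack whose geometric
generic Jacobian is isoconstant, then}
\[
 \dim Z\leq(1+\varepsilon)g.
\]
\emph{In particular, the supersingular locus of $\cM_{g/k}$ has dimension at
most $(1+\varepsilon)g$.}
\medskip

Thus the codimension of the supersingular locus in the $p$-rank zero locus
is at least $g-o(g)$, for every $p$. The theorem is false for curves of
compact type. Indeed, for even $g$, a chain of $g/2$ supersingular curves of
genus two has one parameter for each component and two for each node, hence
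$3g/2-2$ parameters in all. We stress that the theorem is only an upper
bound. It does not determine the dimension of the supersingular locus, which
may be far smaller, and our proof gives no explicit value of $g_0$.

Our second result is the infinitesimal part of the proof. It holds in each
genus.

\medskip
\noindent\textbf{Theorem~\ref{thm:special} (Special line bundles).}
\emph{Let $Z\subseteq\cM_{g/k}$ be an irreducible closed substack whose
geometric generic curve $C$ has isoconstant Jacobian. For every integer $r$
with $2\leq r\leq g/2$, there is a line bundle $\cL$ on $C$ with}
\[
 h^1(C,\cL)\geq r,\qquad h^0(C,\cL)\geq\dim Z-g-2r+5.
\]

Over $\C$, Ciliberto and van der Geer bounded families of Jacobians with
extra endomorphisms by finding products of regular differentials in their
conormal spaces \cite{CilibertoGeer}. Luo and Watanabe use such products in
characteristic $p$ to study ordinary Jacobians over divisors
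\cite[\S\S3--4]{LuoWatanabe}. In Section~\ref{sec:dieudonne} the two factors
of the products are supplied by a horizontal filtration of the Dieudonn\'e
crystal. The line bundle in Theorem~\ref{thm:special} accounts for the
linear relations among these products.

It remains to show that the generic curve of a large family has no such line
bundle. In Section~\ref{sec:degenerations} we mark two points $x,y$ and keep
the class $x-y$ fixed, which is meaningful because the Jacobian is
isoconstant. The resulting family degenerates to a chain of smooth curves,
and on every component the difference of the two special points generates
the Jacobian. We also show that the components inherit almost all of the
excess of the number of moduli over the genus. In
Section~\ref{sec:chains} we use limit linear series and Szemer\'edi's theorem
to bound the special line bundles on a smoothing of such a chain, provided
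that most of its genus lies on small components. In
Section~\ref{sec:proof} we show that this proviso holds when the ratio of the
excess to the genus is nearly maximal.

\section{Twice-marked curves and isoconstant Jacobians}
\label{sec:preliminaries}

In this section we fix notation and define the class of twice-marked curves
to which the degeneration argument applies. We then record two properties
of the cotangent classes at the marked points.

\subsection{Moduli points}
\label{subsec:moduli}

Throughout, $k$ is algebraically closed of characteristic $p>0$, and a
variety is integral. Let $\overline\cM_{g,n/k}$ be the stack of stable
$n$-pointed curves of genus $g$. Its coarse space $\overline M_{g,n/k}$ is
projective, and its formation commutes with extension of the ground field.

Let $X$ be a stable pointed curve over an algebraically closed extension $K$
of $k$. We write $k_X\subseteq K$ for the residue field of its moduli point
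in $\overline M_{g,n/k}$. The curve $X$ descends to the algebraic closure of
$k_X$ in $K$. For an algebraically closed field $\Omega$ between $k$ and
$K$, put
\[
 d_\Omega(X)=\trdeg(\Omega k_X/\Omega).
\]
This is the dimension of the closure of the moduli point in
$\overline M_{g,n/\Omega}$. We say that $X$ \emph{specializes} to a curve
$X'$, possibly defined over another algebraically closed extension of $k$,
if the moduli point of $X'$ in $\overline M_{g,n/k}$ lies in the closure of
that of $X$.

\subsection{Generating points and the excess}
\label{subsec:excess}

We use Chow's theorem in the following form
\cite[Thm.~3.19 and Cor.~3.21]{Conrad}. If $A$ and $B$ are abelian varieties
over a separably closed field $K_0$ and $K/K_0$ is any extension, then every
homomorphism $A_K\to B_K$ and every abelian subvariety of $A_K$ is defined
over $K_0$.

Let $B$ be an abelian variety over an algebraically closed field $K$. A point
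$t\in B(K)$ \emph{generates} $B$ if the subgroup $\Z t$ is Zariski dense.
This condition is insensitive to extension of $K$. The image of a generating
point under a surjective homomorphism generates the target. In particular,
the nonzero multiples of $t$ generate $B$. Any preimage of $t$ under an
isogeny generates the source, since the closure of the subgroup it spans has
dimension $\dim B$.

A smooth twice-marked curve $(C,x,y)$ of genus $g\geq1$, over an
algebraically closed extension of $k$, is \emph{admissible} if $\Jac(C)$ is
isoconstant and $x-y$ generates $\Jac(C)$. Its \emph{excess} is
\[
 e(C,x,y)=d_k(C,x,y)-g.
\]
Since $\dim\overline M_{g,2/k}=3g-1$, the excess is less than $2g$.

\begin{lemma}
\label{lem:generic-admissible}
Let $g\geq2$, and let $Z\subseteq\cM_{g/k}$ be an irreducible closed substack
whose geometric generic Jacobian is isoconstant. Then there is an admissible
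curve of genus $g$ and excess $\dim Z+2-g$.
\end{lemma}

\begin{proof}
Let $C/K$ be the geometric generic curve, and let $(x,y)$ be a geometric
generic point of $C\times C$. Since $C$ has finitely many automorphisms,
$d_k(C,x,y)=\dim Z+2$. Suppose that $x-y$ does not generate. Then $n(x-y)$
lies in a proper abelian subvariety $B$ for some $n\geq1$. By Chow's theorem,
$B$ is defined over $K$. Hence $n(x'-y')\in B(K)$ for all $x',y'\in C(K)$.
These points span the group $\Jac(C)(K)$, a contradiction.
\end{proof}

\subsection{Chains and cotangent classes}
\label{subsec:cotangent}

Let $(X,x,y)$ be a stable twice-marked curve of compact type over an
algebraically closed field. Let $X_1,\ldots,X_\nu$ be the components on the
path from $x$ to $y$ in the dual tree. Each $X_i$ carries two distinct points
$x_i,y_i$, where $x_1=x$, $y_\nu=y$, and $y_i$ is glued to $x_{i+1}$. We call
$X$ a \emph{chain} if it has no other components. The components of a chain
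have positive genus, by stability. A smooth curve is a chain with $\nu=1$.

Let $\cM^{\ct}_{g,2}$ be the stack of stable twice-marked curves of compact
type, and let $\psi_x,\psi_y$ be the classes of the cotangent lines at the
markings. For $0<h<g$, let
\[
 \delta_h\simeq\cM^{\ct}_{h,2}\times\cM^{\ct}_{g-h,2}
\]
be the divisor of curves having a node that separates $x$ from $y$, with
genus $h$ on the side of $x$. Put $\delta=\sum_h\delta_h$.

The inverse image of $\delta_h$ in the universal curve is a sum
$\cX_h'+\cX_h''$, where $\cX_h'$ is the side containing $x$. Both summands
are Cartier divisors, because the universal curve is smooth over the ground
field. Put
\[
 \mathcal D=\cO\Bigl(x-y+\sum_h\cX_h'\Bigr).
\]
Suppose that the node $y_i=x_{i+1}$ of a fiber corresponds to $\delta_h$.
Since $\cO(\cX_h'+\cX_h'')$ is trivial on that fiber, $\cO(\cX_h')$ restricts
to $\cO(-y_i)$ on $X_i$, to $\cO(x_{i+1})$ on $X_{i+1}$, and to the trivial
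bundle on every other component. It follows that
\begin{equation}
\label{eq:difference}
 \mathcal D|_{X_i}\simeq\cO(x_i-y_i)\qquad(1\leq i\leq\nu),
\end{equation}
and that $\mathcal D$ is trivial on the components off the path. Thus
$\mathcal D$ defines a section $\sigma$ of the relative Jacobian, which we
call the \emph{difference section}.

The next lemma is a special case of Hain's formula for the pullback of the
theta class along $\sigma$ \cite{HainNormal}. We give a direct proof that
applies in characteristic $p$.

\begin{lemma}
\label{lem:psi-boundary}
Let $Y$ be a projective variety over an algebraically closed field $\Omega$,
and let $\cX\to Y$ be a family of stable twice-marked curves of compact type,
with Jacobian $\cJ$. Suppose that there are an abelian variety $A/\Omega$, a
point $a\in A(\Omega)$, and a homomorphism $\varphi:A\times Y\to\cJ$ with
$\varphi(a)=\sigma$. Then $\psi_x+\psi_y$ is numerically equivalent to
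$\delta$ on $Y$.
\end{lemma}

\begin{proof}
Let $\mathcal P$ be a Poincar\'e bundle on $\cX\times_Y\cJ$, and consider the
line bundle $\mathcal N=x^*\mathcal P\otimes y^*\mathcal P^{-1}$ on $\cJ$.
Its pullback along the zero section is trivial. Its pullback along $\sigma$
is $x^*\mathcal D\otimes y^*\mathcal D^{-1}$. The classes of $x^*\mathcal D$
and $y^*\mathcal D$ are $\delta-\psi_x$ and $\psi_y$, respectively. Hence
$\varphi^*\mathcal N$ is trivial on $\{0\}\times Y$ and has class
$\delta-\psi_x-\psi_y$ on $\{a\}\times Y$. Since $A$ is connected, this class
is algebraically equivalent to zero.
\end{proof}

\begin{lemma}
\label{lem:psi-positive}
Let $Y$ be a projective variety of dimension $m$ over an algebraically closed
field. Suppose that $Y$ carries a family of stable twice-marked curves of
genus $g\geq1$ with smooth generic fiber.
\begin{enumerate}
\item The classes $\psi_x$ and $\psi_y$ are nef. If $Y\to\overline M_{g,2}$
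is generically finite onto its image, then $\psi_y^m\cdot Y>0$.
\item If $\Pi$ is a product of $m-1$ nef classes and
$\Pi\,\psi_y\cdot Y>0$, then $\Pi\,\psi_x\cdot Y>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify $\overline\cM_{g,2}$ with the universal curve over
$\overline\cM_{g,1}$. Then $\psi_y$ is the class of the relative dualizing
sheaf twisted by the universal section. By Keel's theorem
\cite[Thm.~0.4]{Keel}, this class is nef, and its restriction to every
subvariety not contained in the boundary is big. The same holds for $\psi_x$
by symmetry. This proves (1).

The $\Q$-Cartier class $\psi_x$ is big on the image of $Y$ in
$\overline M_{g,2}$. Therefore, for some $n\geq1$, a positive multiple of
$n\psi_x-\psi_y$ has a nonzero section on this image, and hence on $Y$.
Intersecting with $\Pi$ gives
$n\,\Pi\,\psi_x\cdot Y\geq\Pi\,\psi_y\cdot Y$.
\end{proof}

\section{Dieudonn\'e modules and the Kodaira--Spencer map}
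\label{sec:dieudonne}

In this section we prove Theorem~\ref{thm:special}. The Dieudonn\'e modules
of the fibers of an isoconstant family are lattices in one isocrystal. We
filter them by intersecting with a fixed chain of lattices, as Li and Oort do
in the supersingular case \cite{LiOort}. The filtration is horizontal, and
this constrains the Kodaira--Spencer map.

\subsection{A filtration of a Dieudonn\'e lattice}
\label{subsec:lattices}

Let $W$ be the ring of Witt vectors of $k$, and let $A/k$ be an abelian
variety of dimension $g$. Put
\[
 M_A=H^1_{\mathrm{crys}}(A/W),\qquad N=M_A[1/p],
\]
with Frobenius $F$ and Verschiebung $V=pF^{-1}$. Let $N'$ be the sum of the
isoclinic summands of $N$ on which $V$ has slope at least $1/2$, and let
$\pi:N\to N'$ be the projection. The slopes of $N$ are symmetric about $1/2$,
so $\dim N'\geq g$. In particular, the slopes of $V$ on $N'$, counted with
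multiplicity, have sum at least $g/2$.

The operator $p^{-1}V^2$ has nonnegative slopes on $N'$. Hence
\[
 \Lambda_0=\sum_{i\geq0}(p^{-1}V^2)^i\,\pi(M_A)
\]
is a lattice in $N'$. It is stable under $V$ and $p^{-1}V^2$. Put
$\Lambda_1=V\Lambda_0+p\Lambda_0$, and define $\Lambda_j$ for all $j\in\Z$ by
$\Lambda_{j+2}=p\Lambda_j$. These lattices form a decreasing sequence. Since
$V\Lambda_0\subseteq\Lambda_1$ and $V\Lambda_1\subseteq p\Lambda_0$, we have
\[
 V\Lambda_j\subseteq\Lambda_{j+1}\qquad(j\in\Z).
\]

Let $M\subseteq M_A$ be a lattice stable under $F$ and $V$, so that
$pM\subseteq VM\subseteq M$. Put $M_j=M\cap\pi^{-1}(\Lambda_j)$ and
\[
 a_j(M)=\dim_k\frac{M}{VM+M_j},\qquad
 b_j(M)=\dim_k\frac{VM+M_j}{pM+M_j}.
\]

\begin{lemma}
\label{lem:lattice-count}
One has $a_0(M)=0$, and $b_j(M)\leq a_{j-1}(M)$ for every $j$. If
$\Lambda_j\subseteq p\,\pi(M)$, then $a_j(M)\geq g/2$.
\end{lemma}

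\begin{proof}
The first assertion holds because $M_0=M$. Put $f(j)=\length(M/M_j)$. Since
$VM_{j-1}\subseteq M_j$, the operator $V$ induces a semilinear surjection
from $M/M_{j-1}$ to $(VM+M_j)/M_j$. For $z\in M$, one has $pz\in M_j$ if and
only if $z\in M_{j-2}$. Consequently,
\[
 \length\frac{VM+M_j}{M_j}\leq f(j-1),\qquad
 \length\frac{pM+M_j}{M_j}=f(j-2).
\]
The first relation gives $a_j(M)\geq f(j)-f(j-1)$ for every $j$. The two
together give
\[
 b_j(M)\leq f(j-1)-f(j-2)\leq a_{j-1}(M).
\]
If $\Lambda_j\subseteq p\,\pi(M)$, then $\pi$ identifies $M/(VM+M_j)$ with
$\pi(M)/V\pi(M)$. The length of this module is the sum of the slopes of $V$
on $N'$.
\end{proof}

\subsection{Horizontal quotients of de Rham cohomology}
\label{subsec:horizontal}

Let $S$ be a smooth $k$-variety, and let $\mathcal C\to S$ be a family of
smooth curves of genus $g$, with Jacobian $\cJ$. Let $\cH$ be the first
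relative de Rham cohomology of $\cJ$, with Gauss--Manin connection $\nabla$
and Hodge subbundle $E$. The principal polarization identifies $\cH/E$ with
$E^\vee$. For $s\in S(k)$, we identify $E_s$ with $H^0(C_s,\omega_{C_s})$.

For $\xi\in T_sS$ and $u\in E_s$, let $\theta_\xi(u)\in E_s^\vee$ be the class
modulo $E_s$ of $\nabla_\xi\widetilde u$, where $\widetilde u$ is any local
section of $E$ extending $u$. In every characteristic one has
\begin{equation}
\label{eq:ks}
 \theta_\xi(u)(v)=-\langle\KS_s(\xi),uv\rangle\qquad(u,v\in E_s);
\end{equation}
see \cite[Lemmas~3.4 and~3.5]{LuoWatanabe}. Here
$\KS_s:T_sS\to H^1(C_s,\omega_{C_s}^{-1})$ is the Kodaira--Spencer map, and
the brackets denote Serre duality with $H^0(C_s,\omega_{C_s}^{\otimes2})$.

\begin{proposition}
\label{prop:annihilation}
Suppose that there is an isogeny $\varphi:A\times S\to\cJ$, where $A$ is an
abelian variety over $k$. Let $r$ be an integer with $1\leq r\leq g/2$. For
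every $k$-point $s$ of a dense open subset of $S$, there are subspaces
$U,U'\subseteq H^0(C_s,\omega_{C_s})$ such that
\[
 \dim U\geq r,\qquad\dim U'\geq g-r+1,
\]
and such that all products $uu'$, with $u\in U$ and $u'\in U'$, annihilate
the image of $\KS_s$.
\end{proposition}

\begin{proof}
We construct horizontal quotients of $\cH$, identify their fibers, and then
apply Lemma~\ref{lem:lattice-count}.

\smallskip
\noindent\emph{Step 1: Construct the quotients.}
We may assume that $S$ is affine. Let $R$ be a $p$-adically complete,
formally smooth $W$-algebra lifting its coordinate ring. Evaluating the
Dieudonn\'e crystal of $\cJ$ on $R$ gives a finite projective $R$-module
$\mathbb M$ with connection, whose reduction modulo $p$ is $(\cH,\nabla)$.
This construction is functorial and commutes with base change
\cite[\S2.5]{BBM}. Thus $\varphi$ induces a horizontal map
\[
 \varphi^*:\mathbb M\longrightarrow M_A\otimes_WR,
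\]
where the target has the constant connection.

For $s\in S(k)$, choose a $W$-algebra homomorphism $R\to W$ lifting $s$. Then
$\mathbb M\otimes_RW$ is the Dieudonn\'e module of $\cJ_s$, and $\varphi^*$
identifies it with a lattice $M(s)\subseteq M_A$, compatibly with $F$ and $V$.
The degree of $\varphi$ annihilates $M_A/M(s)$. We can therefore choose $j_0$
such that $\Lambda_{j_0}\subseteq p\,\pi(M(s))$ for all $s$.

For $0\leq j\leq j_0$, let $I_j$ and $G_j$ be the image and the cokernel of
the horizontal map
\[
 \mathbb M\longrightarrow(\Lambda_0/\Lambda_j)\otimes_WR
\]
induced by $\pi\circ\varphi^*$. The kernel of this map is stable under the
connection. Hence $Q_j=I_j/pI_j$ is the quotient of $\cH$ by a
$\nabla$-stable subsheaf.

\smallskip
\noindent\emph{Step 2: Identify the fibers.}
Each $G_j$ is finitely generated and killed by a power of $p$. After
shrinking $S$, we may assume that all the modules $p^iG_j/p^{i+1}G_j$ are
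free over $R/pR$. Since $\Tor_1^R(R/pR,W)=0$, it follows that
$\Tor_1^R(G_j,W)=0$ for every lift $R\to W$ as above. Therefore
$I_j\otimes_RW\to\Lambda_0/\Lambda_j$ is injective, and
\[
 I_j\otimes_RW=M(s)/M(s)_j,\qquad
 (Q_j)_s=M(s)\big/\bigl(pM(s)+M(s)_j\bigr).
\]
Here $(Q_j)_s$ denotes the fiber. By Oda's theorem \cite[Cor.~5.11]{Oda}, the
subspace $E_s$ of $\cH_s=M(s)/pM(s)$ is $VM(s)/pM(s)$. Thus the map
$E_s\to(Q_j)_s$ has rank $b_j(M(s))$, and its cokernel has dimension
$a_j(M(s))$.

\smallskip
\noindent\emph{Step 3: Choose the two subspaces.}
Shrink $S$ again so that every $Q_j$ and every cokernel of $E\to Q_j$ is
locally free. Then the kernel $E_j'$ of $E\to Q_j$ is a subbundle of $E$. The
cokernel is a quotient bundle of $\cH/E=E^\vee$, so its dual is a subbundle
$E_j''$ of $E$.

Fix $s\in S(k)$. By Lemma~\ref{lem:lattice-count}, there is a least $j$ with
$1\leq j\leq j_0$ and $a_j(M(s))\geq r$. For this $j$, the same lemma gives
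$b_j(M(s))\leq r-1$. Hence $U=(E_j'')_s$ and $U'=(E_j')_s$ have the required
dimensions.

Extend $u'\in U'$ to a local section of $E_j'$. This section maps to zero in
$Q_j$, and so do its derivatives. Therefore $\theta_\xi(u')$ vanishes on $U$
for every $\xi\in T_sS$. The proposition now follows from \eqref{eq:ks}.
\end{proof}

\subsection{Counting the products}
\label{subsec:products}

We estimate the span of the products in Proposition~\ref{prop:annihilation}
by the base-point-free pencil trick.

\begin{theorem}[Special line bundles]
\label{thm:special}
Let $Z\subseteq\cM_{g/k}$ be an irreducible closed substack whose geometric
generic curve $C$ has isoconstant Jacobian. For every integer $r$ with
$2\leq r\leq g/2$, there is a line bundle $\cL$ on $C$ with
\begin{equation}
\label{eq:special}
 h^1(C,\cL)\geq r,\qquad h^0(C,\cL)\geq\dim Z-g-2r+5.
\end{equation}
\end{theorem}

\begin{proof}
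Give $Z$ its reduced structure, and choose a smooth variety $S$ that is
\'etale over $Z$. Over an algebraic closure of $k(S)$, there is an isogeny
from a constant abelian variety $A$ to the Jacobian. By Chow's theorem, it is
defined over a finite separable extension of $k(S)$. After replacing $S$ by
another variety \'etale over it, we obtain an isogeny $A\times S\to\cJ$. The
morphism $S\to\cM_{g/k}$ is unramified, so the image of $\KS_s$ has dimension
$\dim Z$ for every $s\in S(k)$.

Let $s$, $U$ and $U'$ be as in Proposition~\ref{prop:annihilation}, and let
$D$ be the divisor of common zeros of $U$. Since $\dim U\geq2$, there are
linearly independent $u_1,u_2\in U$ whose divisor of common zeros is $D$.
Consider the map
\[
 U'\oplus U'\longrightarrow H^0(C_s,\omega_{C_s}^{\otimes2}),\qquad
 (v_1,v_2)\longmapsto u_1v_1+u_2v_2.
\]
An element of its kernel has the form $(fu_2,-fu_1)$ for a rational function
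$f$. Both entries are regular, so $f\in H^0(C_s,\cO(D))$. Hence the image has
dimension at least $2(g-r+1)-h^0(\cO(D))$. This image annihilates the image
of $\KS_s$, and therefore
\[
 \dim Z\leq3g-3-2(g-r+1)+h^0(\cO(D))=g+2r-5+h^0(\cO(D)).
\]
Moreover, $h^1(\cO(D))=h^0(\omega_{C_s}(-D))\geq\dim U\geq r$.

Thus, for all $k$-points $s$ of a dense open subset of $S$, the curve $C_s$
has a line bundle of degree between $0$ and $2g-2$ satisfying
\eqref{eq:special}. The set of points of $S$ whose geometric fiber has such a
line bundle is closed, by semicontinuity and the properness of the relative
Picard scheme in each degree. It therefore contains the generic point.
\end{proof}

\section{Degenerations with constant difference}
\label{sec:degenerations}

We now degenerate an admissible curve while keeping $x-y$ constant. Diaz
\cite{Diaz} and Looijenga \cite{Looijenga} bounded complete families of smooth
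curves by using the loci on which $x-y$ is torsion. On the corresponding
double ramification cycles, Buryak, Shadrin, Spitz, and Zvonkine express
cotangent classes through splittings of the curve \cite{BSSZ}. We use the
same mechanism with a generating point in place of a torsion point. The
generating property passes to every component of the limit, and it will be
needed in Section~\ref{sec:chains}.

\subsection{A complete family of chains}
\label{subsec:complete-family}

\begin{lemma}
\label{lem:model}
Let $\Omega\subseteq K$ be algebraically closed extensions of $k$, and let
$(C,x,y)$ be a smooth twice-marked curve of genus $g\geq1$ over $K$. Suppose
that $K$ is algebraic over $\Omega k_{(C,x,y)}$. Let $A/\Omega$ be an abelian
variety, let $a\in A(\Omega)$ generate $A$, and let $\varphi:A_K\to\Jac(C)$ be
an isogeny with $\varphi(a)=x-y$.

Then there is a normal projective variety $Y/\Omega$, generically finite onto
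its image in $\overline M_{g,2/\Omega}$, that carries a family of chains with
geometric generic fiber $(C,x,y)$. Moreover, $\varphi$ extends to an isogeny
$A\times Y\to\cJ$ with $\varphi(a)=\sigma$.
\end{lemma}

\begin{proof}
The stack $\overline\cM_{g,2/\Omega}$ admits a finite surjection from a scheme
\cite[Thm.~16.6]{LMB}, which is projective because it is finite over the
coarse space. Lift $(C,x,y)$ to a $K$-point of this scheme and take the
closure of its image. Choose an isogeny $\varphi':\Jac(C)\to A_K$ with
$\varphi\varphi'=[n]$ for some $n\geq1$. Let $Y$ be the normalization of the
closure in a finite extension of its function field over which $\varphi$ and
$\varphi'$ are defined.

The generalized Jacobian $\cJ$ of the stable family over $Y$ is a semiabelian
scheme \cite[\S9.4, Thm.~1]{BLR}. Over a normal noetherian base, a homomorphism
of semiabelian schemes on a dense open subset extends uniquely
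\cite[Prop.~I.2.7]{FaltingsChai}. Hence $\varphi$ and $\varphi'$ extend, and
$\varphi\varphi'=[n]$ on $\cJ$. It follows that $\varphi$ is surjective on
every fiber. The fibers of $\cJ$ are therefore abelian varieties, the curves
are of compact type, and $\varphi$ is an isogeny.

The sections $\varphi(a)$ and $\sigma$ agree generically, hence everywhere.
Thus $\sigma$ generates every geometric fiber of $\cJ$. Suppose that a fiber
of the curve has a component off the path from $x$ to $y$. Then some leaf of
its dual tree is off the path, and this leaf has positive genus by stability.
The projection of $\sigma$ to its Jacobian is zero, which is a contradiction.
Hence all the fibers are chains.
\end{proof}

\subsection{Splitting off components with moduli}
\label{subsec:splitting}

The next proposition splits the curve many times, at the cost of one
parameter for each splitting. We use cotangent classes to measure the
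variation of the pieces. Such a class depends on a single component, even
when several nodes appear at once.

\begin{proposition}
\label{prop:splitting}
Let $Y$ be as in Lemma~\ref{lem:model}, and put $m=\dim Y$. For every integer
$L\geq1$, some geometric fiber of the family over $Y$ has at least
$\lfloor m/(L+1)\rfloor$ components satisfying
\[
 d_\Omega(X_i,x_i,y_i)\geq L.
\]
\end{proposition}

\begin{proof}
We say that a component of a chain \emph{starts at $h$} if the components
preceding it have total genus $h$. Over $\delta_h$, the part of the curve
beginning with this component is a family of twice-marked curves of genus
$g-h$, which we call the \emph{tail at $h$}. Let $\psi_{(h)}$ be the cotangent
class at its first marking. The cotangent class at its second marking is
$\psi_y$. The tail at $0$ is the whole curve, and $\psi_{(0)}=\psi_x$. All
these classes are nef.

Put $T=\lfloor m/(L+1)\rfloor$. We construct subvarieties
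$Y=Y_0\supset Y_1\supset\cdots\supset Y_T$, with $\dim Y_t=m-t$, and integers
$h_1<\cdots<h_T$, having the following properties for each $t$.
\begin{enumerate}
\item For every $j\leq t$, the geometric generic chain over $Y_t$ has a
component starting at $h_j$, and this component is not the last one.
\item With $\Pi_t=\psi_{(h_1)}^L\cdots\psi_{(h_t)}^L$, one has
$\Pi_t\,\psi_y^{\,m-t(L+1)}\cdot Y_t>0$.
\end{enumerate}
For $t=0$, property (2) is Lemma~\ref{lem:psi-positive}(1).

Suppose that $Y_t$ has been constructed and that $t<T$. Put
$m'=m-t(L+1)$, so that $m'\geq L+1$. Let $h=h_{t+1}$ be the integer at which
the last component of the generic chain over $Y_t$ starts. By (1), it exceeds
$h_1,\ldots,h_t$. The tail at $h$ is a family over $Y_t$ with smooth generic
fiber. Its boundary class is therefore represented by an effective Cartier
divisor $\delta'$ on $Y_t$, supported where the tail is reducible.

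The Jacobian of the tail is a direct factor of $\cJ|_{Y_t}$. By
\eqref{eq:difference}, the projection to this factor sends $\sigma$ to the
difference section of the tail. Lemma~\ref{lem:psi-boundary} then shows that
$\delta'$ is numerically equivalent to $\psi_{(h)}+\psi_y$. Applying
Lemma~\ref{lem:psi-positive}(2) to the tail $L$ times, we deduce from (2) that
\[
 \Pi_t\,\psi_{(h)}^L\,\psi_y^{\,m'-L}\cdot Y_t>0.
\]
Since products of nef classes are nonnegative, it follows that
\[
 \Pi_t\,\psi_{(h)}^L\,\psi_y^{\,m'-L-1}\,\delta'\cdot Y_t>0.
\]
Thus the class $\Pi_t\,\psi_{(h)}^L\,\psi_y^{\,m'-L-1}$ has positive degree on
some irreducible component $Y_{t+1}$ of $\delta'$. This is (2) for $t+1$. The
tail at $h$ is reducible over $Y_{t+1}$, which gives (1).

Now take the geometric generic chain over $Y_T$, and consider its component
starting at $h_j$, of genus $g'$ say. The part of the family lying between
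the two special points of this component defines a morphism
$Y_T\to\overline M_{g',2/\Omega}$. The class $\psi_{(h_j)}$ is pulled back
along this morphism. By (2), its $L$th power is not numerically trivial, so
the image has dimension at least $L$. The components starting at
$h_1,\ldots,h_T$ are therefore as required.
\end{proof}

\subsection{The excess of the components}
\label{subsec:component-excess}

We now count parameters over $k$. Some of them are accounted for by the
point $a$, and the others by the variety $Y$.

\begin{proposition}
\label{prop:degeneration}
Let $(C,x,y)$ be an admissible curve of genus $g$ and excess $e$, and let
$L\geq1$ be an integer. Then $(C,x,y)$ specializes to a chain all of whose
components $(X_i,x_i,y_i)$ are admissible. Moreover, the chain can be chosen
so that, writing $g_i$ and $e_i$ for the genus and the excess of $X_i$, there
is a set $I$ of indices with $g_i\geq L/3$ for $i\in I$ and
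\begin{equation}
\label{eq:excess}
 \sum_{i\in I}\min(e_i,L)\geq e-L-\frac{3g}{L+1}.
\end{equation}
\end{proposition}

\begin{proof}
We may take the ground field $K$ of $(C,x,y)$ to be the algebraic closure of
$k_{(C,x,y)}$; the curve remains admissible by Chow's theorem. Choose an
abelian variety $A/k$, an isogeny $\varphi:A_K\to\Jac(C)$, and a point
$a\in A(K)$ with $\varphi(a)=x-y$. Then $a$ generates $A_K$. Let $\Omega$ be
the algebraic closure in $K$ of the residue field $k(a)$, and put
\[
 n=\trdeg(\Omega/k),\qquad m=\trdeg(K/\Omega).
\]
Thus $n+m=g+e<3g$. Lemma~\ref{lem:model} gives a variety $Y$ of dimension
$m$. Let $X$ be the chain given by Proposition~\ref{prop:splitting}, defined
over an algebraically closed field $K'\supseteq\Omega$. Since $Y$ is
irreducible, $(C,x,y)$ specializes to $X$. Let $I$ index
$T=\lfloor m/(L+1)\rfloor$ components with $d_\Omega(X_i,x_i,y_i)\geq L$.

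We have an isogeny $A_{K'}\to\prod_i\Jac(X_i)$ sending $a$ to $(x_i-y_i)_i$.
By Chow's theorem, the reduced identity component of the kernel of
$A_{K'}\to\Jac(X_i)$ is defined over $k$. Let $A_i/k$ be the quotient of $A$
by this subvariety, and let $a_i\in A_i(\Omega)$ be the image of $a$. We
obtain isogenies
\[
 \varphi_i:(A_i)_{K'}\longrightarrow\Jac(X_i),\qquad\varphi_i(a_i)=x_i-y_i.
\]
In particular, every component is admissible.

Put $n_i=\trdeg(k(a_i)/k)$, so that $n_i\leq g_i$. The morphism
$A\to\prod_iA_i$ is an isogeny, so $k(a)$ is algebraic over the compositum of
the fields $k(a_i)$. Hence $n\leq\sum_in_i$, and
\begin{equation}
\label{eq:deficiency}
 \sum_{i\in I}(g_i-n_i)\leq\sum_i(g_i-n_i)\leq g-n=m-e.
\end{equation}

Let $K_i$ be the algebraic closure of $k_{(X_i,x_i,y_i)}$ in $K'$. The curve
$(X_i,x_i,y_i)$ descends to $K_i$, and so does $\varphi_i$, again by Chow's
theorem. The fibers of $\varphi_i$ are finite, so $k(a_i)\subseteq K_i$. If
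$i\in I$, then $K_i$ contains $L$ elements that are algebraically independent
over $\Omega$, and hence over its subfield $k(a_i)$. Therefore
\[
 3g_i-1\geq g_i+e_i=\trdeg(K_i/k)\geq L+n_i\qquad(i\in I).
\]
This gives $g_i\geq L/3$ and $\min(e_i,L)\geq L-(g_i-n_i)$. Summing over $I$
and using \eqref{eq:deficiency}, we find
\[
 \sum_{i\in I}\min(e_i,L)\geq e-(m-TL).
\]
Finally, $m-TL=\bigl(m-T(L+1)\bigr)+T\leq L+3g/(L+1)$.
\end{proof}

\section{Linear series on long chains}
\label{sec:chains}

Welters observed that a chain of elliptic curves behaves like a general curve
in Brill--Noether theory, in any characteristic, when the differences
$x_i-y_i$ are not torsion \cite{Welters}. The components of our chains can
have higher genus and can themselves be special. In this section we prove a
weaker, asymptotic statement for such chains.

\subsection{Progressions in a theta divisor}
\label{subsec:progressions}

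The following lemma is a uniform version, for translations, of the
density-zero statement known in the dynamical Mordell--Lang problem; compare
\cite{BGT}. We include the proof because we need a bound that does not depend
on the curve or on the characteristic.

\begin{lemma}
\label{lem:progressions}
Let $H\geq1$ and $\eta>0$. There is an integer $N_0$, depending only on $H$
and $\eta$, with the following property. Let $X$ be a smooth curve of genus
$h$ over an algebraically closed field, where $1\leq h\leq H$. Let
$\mathcal N$ be a line bundle of degree $h-1$, and let $\tau$ be a line
bundle of degree zero that generates $\Jac(X)$. Then, for every $N\geq N_0$,
\[
 \#\bigl\{\alpha\in\Z:0\leq\alpha<N,\
 h^0(X,\mathcal N\otimes\tau^{\alpha})>0\bigr\}<\eta N.
\]
\end{lemma}

\begin{proof}
It suffices to treat one value of $h$. Choose a scheme $B$ of finite type over
$\Z$ with a smooth surjection to the stack of smooth one-pointed curves of
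genus $h$. Let
\[
 P=\Pic^{h-1}\times_B\Pic^0
\]
be the product of the relative Picard schemes of the curve over $B$. For
$\ell\geq0$, let $P_\ell\subseteq P$ be the set of points
$(X,\mathcal N,\tau)$ such that $h^0(\mathcal N\otimes\tau^\alpha)>0$ whenever
$|\alpha|\leq\ell$. These sets are closed by semicontinuity, and they decrease
with $\ell$. Since $P$ is noetherian, there is an $\ell$ with
$P_\ell=P_{\ell'}$ for all $\ell'\geq\ell$.

Suppose that the set in the statement contains an arithmetic progression with
$2\ell+1$ terms, middle term $\alpha_0$, and difference $q\geq1$. Then
$(X,\mathcal N\otimes\tau^{\alpha_0},\tau^q)$ lies in $P_\ell$. Hence
$\mathcal N\otimes\tau^{\alpha_0+q\alpha}$ is effective for every
$\alpha\in\Z$. These line bundles are dense in $\Pic^{h-1}(X)$, since $\tau^q$
generates $\Jac(X)$. This is impossible, because the effective classes form a
closed subset of dimension $h-1$.

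Thus the set has no progression with $2\ell+1$ terms. By Szemer\'edi's theorem
\cite{Szemeredi}, every subset of $\{0,\ldots,N-1\}$ with at least $\eta N$
elements contains such a progression, once $N$ is large in terms of $\eta$
and $\ell$.
\end{proof}

\subsection{Special line bundles on a smoothing}
\label{subsec:smoothing}

\begin{proposition}
\label{prop:brill-noether}
Let $H\geq1$ and $\gamma>0$. There is an integer $g_*$, depending only on $H$
and $\gamma$, with the following property. Suppose that a smooth twice-marked
curve $(C,x,y)$ of genus $g\geq g_*$ specializes to a chain such that
\begin{enumerate}
\item $x_i-y_i$ generates $\Jac(X_i)$ for every $i$, and
\item the components of genus greater than $H$ have total genus at most
$\gamma g/2$.
\end{enumerate}
Then every line bundle $\cL$ on $C$ satisfies
$\min\bigl(h^0(\cL),h^1(\cL)\bigr)<\gamma g$.
\end{proposition}

\begin{proof}
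Suppose that $h^0(\cL)\geq\gamma g$ and $h^1(\cL)\geq\gamma g$. Put
$w=\deg\cL$ and $r=h^0(\cL)-1$. Then $0\leq w\leq2g-2$, and Riemann--Roch gives
\[
 w-r=g-h^1(\cL)\leq g-\gamma g.
\]
The hypotheses and the existence of a line bundle with these invariants are
unchanged by extension of algebraically closed fields. We may therefore
realize the specialization by a stable family over a discrete valuation ring
with algebraically closed residue field, in such a way that $\cL$ is defined
on the generic fiber. Resolving the singularities of the total space inserts
chains of rational curves at the nodes. We keep the notation $(X_i,x_i,y_i)$,
$1\leq i\leq\nu$, for the components of the new special fiber, so that the
genus $g_i$ may now be zero.

The limit of the complete linear series of $\cL$ consists of a line bundle
$\cL_i$ of degree $w$ on each $X_i$ and a subspace
$\Gamma_i\subseteq H^0(X_i,\cL_i)$ of dimension $r+1$. Let
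\[
 \alpha_{i,0}<\cdots<\alpha_{i,r},\qquad\beta_{i,0}>\cdots>\beta_{i,r}
\]
be the orders of vanishing of the nonzero elements of $\Gamma_i$ at $x_i$ and
at $y_i$, respectively. They satisfy the Eisenbud--Harris inequalities
\begin{equation}
\label{eq:compatibility}
 \alpha_{i+1,j}+\beta_{i,j}\geq w\qquad(1\leq i<\nu,\ 0\leq j\leq r)
\end{equation}
\cite[\S2]{EisenbudHarris}. This part of the theory holds in every
characteristic; see \cite{Osserman}.

The elements of $\Gamma_i$ vanishing to order at least $\alpha_{i,j}$ at $x_i$
form a subspace of dimension $r+1-j$. Those vanishing to order at least
$\beta_{i,j}$ at $y_i$ form a subspace of dimension $j+1$. The two subspaces
meet nontrivially, so
\begin{equation}
\label{eq:effective}
 h^0\bigl(X_i,\cL_i(-\alpha_{i,j}x_i-\beta_{i,j}y_i)\bigr)>0.
\end{equation}
In particular, $z_{i,j}=w-\alpha_{i,j}-\beta_{i,j}$ is nonnegative. By
\eqref{eq:compatibility}, we have $z_{i,j}\leq\alpha_{i+1,j}-\alpha_{i,j}$ for
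$i<\nu$. Since $\alpha_{1,j}\geq j$ and $\beta_{\nu,j}\geq r-j$, it follows
that
\[
 \sum_iz_{i,j}\leq w-\beta_{\nu,j}-\alpha_{1,j}\leq w-r.
\]
Consequently,
\begin{equation}
\label{eq:defect}
 \sum_i(g_i-z_{i,j})\geq\gamma g\qquad(0\leq j\leq r).
\end{equation}

Call a pair $(i,j)$ \emph{special} if $1\leq g_i\leq H$ and $z_{i,j}<g_i$. In
\eqref{eq:defect}, the terms with $g_i>H$ contribute at most $\gamma g/2$. The
other terms are at most $g_i$ for special pairs, and at most zero otherwise.
Hence, for each $j$, the sum of $g_i$ over the special pairs $(i,j)$ is at
least $\gamma g/2$. There are $r+1\geq\gamma g$ values of $j$, and
$\sum_ig_i=g$. Therefore some index $i$ belongs to at least $\gamma^2g/2$
special pairs.

Fix this $i$, and put
\[
 \mathcal N=\cL_i\bigl(-(w-g_i+1)y_i\bigr),\qquad\tau=\cO(y_i-x_i).
\]
Then $\mathcal N$ has degree $g_i-1$, and $\tau$ generates $\Jac(X_i)$. For a
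special pair $(i,j)$, the line bundle $\mathcal N\otimes\tau^{\alpha_{i,j}}$ is
the twist of the line bundle in \eqref{eq:effective} by the effective divisor
$(g_i-1-z_{i,j})y_i$. It therefore has a nonzero section. The integers
$\alpha_{i,j}$ are distinct and lie between $0$ and $2g-2$. For large $g$, this
contradicts Lemma~\ref{lem:progressions} with $N=2g$ and $\eta=\gamma^2/4$.
\end{proof}

\section{Proof of the dimension bound}
\label{sec:proof}

For $g\geq1$, let $e_{\max}(g)$ be the largest excess of an admissible curve of
genus $g$, where $k$ ranges over all algebraically closed fields of positive
characteristic. Admissible curves exist in every genus: as in
Lemma~\ref{lem:generic-admissible}, one can mark two generic points on a curve
over $k$. Thus $e_{\max}(g)$ is an integer less than $2g$.

\subsection{Curves of nearly maximal excess}
\label{subsec:maximal-excess}

Proposition~\ref{prop:degeneration} does not bound the genera of the components
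of the chain. However, a component contributes at most $L$ to
\eqref{eq:excess}, whatever its genus. If the original curve has nearly
maximal excess, this leaves little room for large components.

\begin{proposition}
\label{prop:sublinear}
One has $\limsup_{g\to\infty}e_{\max}(g)/g\leq0$.
\end{proposition}

\begin{proof}
Denote the upper limit by $\rho$, and suppose that $\rho>0$. Note that
$\rho\leq2$. Put
\[
 \gamma=\rho/7,\qquad\eta=\rho\gamma/8,
\]
so that $\eta<\rho/2$. Choose an integer $L$ such that $3/(L+1)\leq\eta$ and
\begin{equation}
\label{eq:choice-L}
 e_{\max}(h)\leq(\rho+\eta)h\qquad\text{for all }h\geq L/3.
\end{equation}
Choose an integer $H\geq L/\eta$. By the definition of $\rho$, there are
admissible curves $(C,x,y)$ of arbitrarily large genus $g$ whose excess
satisfies $e\geq(\rho-\eta)g$. We take $g$ large in terms of $\rho$, $L$
and $H$.

Let $Z\subseteq\cM_{g/k}$ be the closure of the point defined by $C$. Its
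geometric generic Jacobian is isoconstant, and
\[
 \dim Z\geq g+e-2\geq g+\rho g/2.
\]
The integer $r=\lceil\gamma g\rceil$ lies between $2$ and $g/2$, since
$\gamma\leq2/7$. Theorem~\ref{thm:special} gives a line bundle $\cL$ on $C$
with
\begin{equation}
\label{eq:very-special}
 h^1(\cL)\geq\gamma g,\qquad
 h^0(\cL)\geq\rho g/2-2\gamma g\geq\gamma g.
\end{equation}

Now apply Proposition~\ref{prop:degeneration} to $(C,x,y)$ and $L$. Let $G$ be
the total genus of the components of the resulting chain with $g_i>H$. If
$i\in I$ and $g_i\leq H$, then $e_i\leq(\rho+\eta)g_i$ by \eqref{eq:choice-L},
because the component is admissible and $g_i\geq L/3$. If $g_i>H$, then
$L\leq\eta g_i$. Hence
\[
 \sum_{i\in I}\min(e_i,L)\leq(\rho+\eta)(g-G)+\eta G=(\rho+\eta)g-\rho G.
\]
On the other hand, $L\leq\eta g$ for large $g$, so \eqref{eq:excess} gives
\[
 \sum_{i\in I}\min(e_i,L)\geq(\rho-3\eta)g.
\]
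It follows that $G\leq4\eta g/\rho=\gamma g/2$. The chain thus satisfies both
hypotheses of Proposition~\ref{prop:brill-noether}. For $g\geq g_*$, that
proposition contradicts \eqref{eq:very-special}.
\end{proof}

\subsection{Isoconstant families and the supersingular locus}
\label{subsec:conclusion}

\begin{theorem}[Dimension bound]
\label{thm:dimension}
For every $\varepsilon>0$ there is an integer $g_0$ with the following
property. Let $k$ be an algebraically closed field of characteristic $p>0$, let
$g\geq g_0$, and let $Z\subseteq\cM_{g/k}$ be an irreducible closed substack
whose geometric generic Jacobian is isoconstant. Then
\[
 \dim Z\leq(1+\varepsilon)g.
\]
In particular, the supersingular locus of $\cM_{g/k}$ has dimension at most
$(1+\varepsilon)g$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:sublinear}, there is a $g_0\geq2$ such that
$e_{\max}(g)\leq\varepsilon g$ for all $g\geq g_0$. This integer does not depend
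on $p$ or $k$. Lemma~\ref{lem:generic-admissible} gives
\[
 \dim Z\leq g-2+e_{\max}(g)\leq(1+\varepsilon)g.
\]

The supersingular locus is closed, by the specialization theorem for Newton
polygons \cite[Thm.~2.3.1]{KatzSlope}. Let $Z$ be one of its irreducible
components. Its geometric generic Jacobian is supersingular, and hence is
isogenous to a power of a supersingular elliptic curve
\cite[Thm.~4.2]{Oort}. Such an elliptic curve is defined over
$\overline\F_p\subseteq k$. The Jacobian is therefore isoconstant, and the
first assertion applies to $Z$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AchterPries}
J.~Achter and R.~Pries, \emph{Generic Newton polygons for curves of given
$p$-rank}, in: Algebraic curves and finite fields, De Gruyter, 2014;
arXiv:1311.5846.

\bibitem{BGT}
J.~Bell, D.~Ghioca, and T.~Tucker, \emph{The dynamical Mordell--Lang problem
for Noetherian spaces}, Funct. Approx. Comment. Math. \textbf{53} (2015),
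313--328.

\bibitem{BBM}
P.~Berthelot, L.~Breen, and W.~Messing, \emph{Th\'eorie de Dieudonn\'e
cristalline II}, Lecture Notes in Math. 930, Springer, 1982.

\bibitem{BLR}
S.~Bosch, W.~L\"utkebohmert, and M.~Raynaud, \emph{N\'eron models}, Springer,
1990.

\bibitem{BSSZ}
A.~Buryak, S.~Shadrin, L.~Spitz, and D.~Zvonkine, \emph{Integrals of
$\psi$-classes over double ramification cycles}, Amer. J. Math. \textbf{137}
(2015), 699--737.

\bibitem{CilibertoGeer}
C.~Ciliberto and G.~van der Geer, \emph{Subvarieties of the moduli space of
curves parametrizing Jacobians with non-trivial endomorphisms}, Amer. J. Math.
\textbf{114} (1992), 551--570.

\bibitem{Conrad}
B.~Conrad, \emph{Chow's $K/k$-image and $K/k$-trace, and the Lang--N\'eron
theorem}, Enseign. Math. \textbf{52} (2006), 37--108.

\bibitem{Diaz}
S.~Diaz, \emph{A bound on the dimensions of complete subvarieties of
$\mathcal M_g$}, Duke Math. J. \textbf{51} (1984), 405--408.

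\bibitem{EisenbudHarris}
D.~Eisenbud and J.~Harris, \emph{Limit linear series: basic theory}, Invent.
Math. \textbf{85} (1986), 337--371.

\bibitem{FaberGeer}
C.~Faber and G.~van der Geer, \emph{Complete subvarieties of moduli spaces and
the Prym map}, J. Reine Angew. Math. \textbf{573} (2004), 117--137.

\bibitem{FaltingsChai}
G.~Faltings and C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer,
1990.

\bibitem{GeerVlugt}
G.~van der Geer and M.~van der Vlugt, \emph{Reed--Muller codes and
supersingular curves.~I}, Compositio Math. \textbf{84} (1992), 333--367.

\bibitem{HainNormal}
R.~Hain, \emph{Normal functions and the geometry of moduli spaces of curves},
in: Handbook of moduli, Vol.~I, International Press, 2013, 527--578.

\bibitem{Harashita}
S.~Harashita, \emph{Supersingular abelian varieties and curves, and their
moduli spaces, with a remark on the dimension of the moduli of supersingular
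curves of genus 4}, RIMS K\^oky\^uroku Bessatsu \textbf{B90} (2022), 1--16.

\bibitem{KatzSlope}
N.~Katz, \emph{Slope filtration of $F$-crystals}, Ast\'erisque \textbf{63}
(1979), 113--163.

\bibitem{Keel}
S.~Keel, \emph{Basepoint freeness for nef and big line bundles in positive
characteristic}, Ann. of Math. \textbf{149} (1999), 253--286.

\bibitem{LMB}
G.~Laumon and L.~Moret-Bailly, \emph{Champs alg\'ebriques}, Springer, 2000.

\bibitem{LiOort}
K.-Z.~Li and F.~Oort, \emph{Moduli of supersingular abelian varieties}, Lecture
Notes in Math. 1680, Springer, 1998.

\bibitem{Looijenga}
E.~Looijenga, \emph{On the tautological ring of $\mathcal M_g$}, Invent. Math.
\textbf{121} (1995), 411--419.

\bibitem{LuoWatanabe}
M.~Luo and T.~Watanabe, \emph{Monodromy of divisors in moduli spaces of curves
in positive characteristic}, arXiv:2611.36544 (2026).

\bibitem{Oda}
T.~Oda, \emph{The first de Rham cohomology group and Dieudonn\'e modules}, Ann.
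Sci. \'Ecole Norm. Sup. (4) \textbf{2} (1969), 63--135.

\bibitem{Oort}
F.~Oort, \emph{Subvarieties of moduli spaces}, Invent. Math. \textbf{24}
(1974), 95--119.

\bibitem{Osserman}
B.~Osserman, \emph{A simple characteristic-free proof of the Brill--Noether
theorem}, arXiv:1108.4967.

\bibitem{PriesSurvey}
R.~Pries, \emph{The Torelli locus and Newton polygons}, arXiv:2509.00998
(2025).

\bibitem{Szemeredi}
E.~Szemer\'edi, \emph{On sets of integers containing no $k$ elements in
arithmetic progression}, Acta Arith. \textbf{27} (1975), 199--245.

\bibitem{UrbanikYang}
D.~Urbanik and Z.~Yang, \emph{Special loci in the moduli of curves},
arXiv:2610.08382 (2026).

\bibitem{Welters}
G.~Welters, \emph{A theorem of Gieseker--Petri type for Prym varieties}, Ann.
Sci. \'Ecole Norm. Sup. (4) \textbf{18} (1985), 671--683.

\end{thebibliography}

\end{document}
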